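\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Th}[Le]{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Le]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title[Global Einstein metrics and Aloff-Wallach spaces]{Global Einstein metrics with Aloff-Wallach spaces as principal orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25, Secondary 53C30, 34B16}

\begin{abstract}
We construct Einstein metrics of cohomogeneity one on closed simply connected eight-manifolds of infinitely many homotopy types. The principal orbits are Aloff-Wallach spaces and the singular orbits are $S^5$, $\CP^2$ or the flag manifold $SU(3)/U(1)^2$. Up to finitely many cases, we determine which homogeneous $S^2$-bundles over the flag manifold carry an invariant Einstein metric. We also determine all complex line bundles over the flag manifold which carry a complete invariant Ricci-flat metric.
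\end{abstract}

\maketitle

\section{Introduction}

Near a singular orbit, the Einstein equation for a metric of cohomogeneity one has many solutions (see Eschenburg, Wang \cite{EW}). It is much harder to decide which of them extend to complete metrics, and especially to metrics on closed manifolds. We study this question when the principal orbit is an Aloff-Wallach space $N^{k,l}=SU(3)/U(1)_{k,l}$ or a finite quotient of it.

For these orbits, Reidegeld \cite{Rei} obtained Spin($7$)-metrics and Einstein metrics on tubular neighborhoods of the singular orbits $\F=SU(3)/U(1)^2$, $S^5$ and $\CP^2$. Complete Spin($7$)-metrics were constructed by Bazaikin \cite{Baz}, Lehmann \cite{Leh} and Chi \cite{Chi1}, \cite{Chi2}. Less is known about the other Einstein metrics. The closed examples of which we are aware are homogeneous, K\"ahler (see Koiso, Sakane \cite{KS}), or of Page type over a K\"ahler-Einstein base (see B\'erard-Bergery \cite{BB}; Page, Pope \cite{PP}). We know of none whose principal orbit is a generic $N^{k,l}$, that is, one with $kl(k-l)\neq0$ in the normalization $k\geq l\geq0$.

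To state our results, recall that a complex line bundle $L_n$ over $\F$ is determined by its degrees $n=(n_1,n_2,n_3)$ on the three root spheres, where $n_1+n_2+n_3=0$. Its circle bundle is a finite quotient of an Aloff-Wallach space if $n\neq0$. We call a metric \emph{invariant} if it is preserved by $SU(3)$ and by the rotation of the circles. For generic Aloff-Wallach spaces, every $SU(3)$-invariant metric is of this kind up to an equivariant diffeomorphism. We prove the following.

\begin{enumerate}
\item The $S^2$-bundle $\mathbb{P}(L_n\oplus\mathbb{C})$ has no invariant Einstein metric if $\min|n_i|\geq2$. It has one for all but finitely many $n$ with $\min|n_i|\leq1$. These manifolds realize infinitely many homotopy types (Theorem \ref{ThS2}).
\item Infinitely many pairwise non-homeomorphic $S^4$-bundles over $\CP^2$ have an invariant Einstein metric with a generic principal orbit (Theorem \ref{ThS4}). An $S^3$-bundle over $S^5$ has one with principal orbit $N^{1,-1}$ (Theorem \ref{ThS5}).
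\item $L_n$ has a complete invariant Ricci-flat metric if and only if $\min|n_i|\leq1$ or $(|n_1|,|n_2|,|n_3|)$ is a permutation of $(2,2,4)$ (Theorem \ref{ThRF}).
\end{enumerate}

Each of the three singular orbits of \cite{Rei} thus occurs in a new closed Einstein manifold. Our bound on the finitely many exceptions in (1) is not effective, and we do not decide whether there are any.

The closed examples are obtained by finding a totally geodesic principal orbit and reflecting in it. This method, together with the linearization along the sine cone over a homogeneous Einstein metric, goes back to B\"ohm \cite{Boe}. It was developed further for systems with two metric functions by Chi \cite{Chi3}, \cite{Chi4}. Einstein metrics on $S^7$ with principal orbit $\F$ were found by Siffert \cite{Sif}. Our system has four functions, and the shooting problem has three parameters. The main observation is that for $N^{1,-1}$ three ratios of the metric functions obey a maximum principle. This allows a degree argument in the spirit of Wa\.zewski \cite{Waz}. We then replace the singular orbit $S^5$ by a small Schwarzschild, Taub-bolt or Taub-NUT fiber. Inserting such fibers into collapsed circle bundles is a familiar idea (see Foscolo \cite{Fos}).

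Section \ref{SecTools} contains general tools and Section \ref{SecAW} describes the manifolds. The singular orbits $S^5$, $\F$ and $\CP^2$ are treated in Sections \ref{SecS5}, \ref{SecF} and \ref{SecCP}.

\section{Cohomogeneity-one Einstein metrics}\label{SecTools}

Let $g=dt^2+g_t$ be a metric of cohomogeneity one with compact seven-dimensional principal orbits. We assume that $g_t$ has coefficients $a_i(t)^2$ on fixed summands of dimensions $d_i$ and that the Ricci tensor of $g$ is diagonal. Let $r_i$ be the Ricci eigenvalues and $\Scal$ the scalar curvature of $g_t$. We put
\[
X_i=a_i'/a_i,\qquad v=\prod a_i^{d_i},\qquad H=v'/v,\qquad |X|^2=\sum d_iX_i^2 .
\]
The equation $\mathrm{Ric}=\lambda g$ is equivalent to (see \cite{EW})
\begin{align}
X_i'+HX_i&=r_i-\lambda, \label{E}\\
H'+|X|^2&=-\lambda. \label{R}
\end{align}
Given \eqref{E}, equation \eqref{R} says that $\mathcal{C}=H^2-|X|^2-\Scal+6\lambda$ vanishes. By \eqref{E}, $v^2\mathcal{C}$ is constant. If $g$ extends smoothly to a singular orbit, then $\mathcal{C}$ is bounded there and \eqref{R} follows from \eqref{E}.

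\begin{Le}\label{LeExist}
If $\lambda\geq0$, a solution can be continued as long as $H\geq0$. If $\lambda>0$ and $H$ is initially positive, $H$ has a transversal zero in finite time.
\end{Le}

\begin{proof}
By \eqref{R}, $H$ and $\int|X|^2$ are bounded while $H\geq0$. On a bounded interval the $\log a_i$, and hence the $r_i$, are therefore bounded. Then \eqref{E} bounds the $X_i$. The second claim follows from $H'\leq-\lambda$.
\end{proof}

If a solution starts smoothly at a singular orbit and all $X_i$ vanish at a time $T$, it is symmetric about $T$. It then defines an Einstein metric on the double of the disc bundle $\{t\leq T\}$. To start solutions we use the following standard result.

\begin{Th}\label{ThIVP} (See Foscolo, Haskins \cite[Theorem 4.7]{FH}.)
Let $\Theta(t,Z)$ be smooth, let $\Theta(0,Z_0)=0$, and assume that no eigenvalue of $\partial_Z\Theta(0,Z_0)$ is a positive integer. Then $tZ'=\Theta(t,Z)$ has a unique smooth solution near $t=0$ with $Z(0)=Z_0$. It depends continuously on $Z_0$ among the points satisfying these conditions.
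\end{Th}

Parameters can be included as constant unknowns. If $\Theta$ is even in $t$, so is the solution. Our topological tool is the next lemma.

\begin{Le}\label{LeTop}
Let $\mathcal{P}=[\kappa_-,\kappa_+]\times[\lambda_-,\lambda_+]\times[w_-,w_+]$ have coordinates $(\kappa,\lambda,w_0)$. Let $P_0,\dots,P_3:\mathcal{P}\to[0,\infty)$ be continuous with $P_0P_1P_2P_3=0$. Assume that
\begin{enumerate}
\item $P_1>0$ if $\kappa=\kappa_-$ or $w_0=w_+$,
\item $P_3>0$ if $w_0=w_-$,
\item $P_1+P_2>0$ if $\kappa=\kappa_+$ or $\lambda=\lambda_+$,
\item $P_0+P_1+P_3>0$ if $\lambda=\lambda_-$,
\item $P_0P_2>0$ if $\kappa=\kappa_+$ and $\lambda=\lambda_-$.
\end{enumerate}
Then the four functions have a common zero.
\end{Le}

\begin{proof}
Let $\Psi=P_1-P_3+i(P_0P_2-P_1P_3)$. Since the product of the $P_j$ vanishes, $\Psi=0$ is equivalent to $P_1=P_3=P_0P_2=0$. So we need a zero of $(\Psi,P_0-P_2):\mathcal{P}\to\mathbb{C}\times\mathbb{R}$. At a zero of $\Psi$ on the face $\lambda=\lambda_-$ we have $P_0-P_2>0$ by (4). At a zero on another face we have $P_0-P_2<0$ by (1)--(3). The degree of our map is therefore, up to sign, the winding number of $\Psi$ along the boundary of the face $\lambda=\lambda_-$.

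On the edge in (5) we have $P_1P_3=0$ and $\operatorname{Im}\Psi>0$. By (1) and (2), $\operatorname{Re}\Psi$ has opposite signs at its two ends. On the other three edges $P_1+P_3>0$, so $\Psi$ avoids $i[0,\infty)$. The winding number is thus $\pm1$.
\end{proof}

\section{The geometry of the Aloff-Wallach spaces}\label{SecAW}

The tangent space of $\F$ is the sum of three root planes $V_1,V_2,V_3$ with coroots $(1,-1,0)$, $(-1,0,1)$, $(0,1,-1)$. The degrees $n_i$ of $L_n$ are the values of its weight on these coroots. The circle bundle of $L_n$ is $N^{k,l}/\mathbb{Z}_d$ if $n=d\,(k+l,-l,-k)$ with $k,l$ coprime. Let $\theta$ be its invariant connection form, with period $2\pi$, and let $Q(X,Y)=-\frac12\mathrm{tr}(XY)$. The isotropy group of $SU(3)\times U(1)$ acts on the $V_i$ by inequivalent nontrivial representations. Hence every invariant metric has the form
\[
g=dt^2+a^2Q|_{V_1}+b^2Q|_{V_2}+c^2Q|_{V_3}+f^2\theta^2 .
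\]
We write $(a_1,\dots,a_4)=(a,b,c,f)$. The Ricci tensor is diagonal, and for $\{i,j,k\}=\{1,2,3\}$ we have
\begin{equation}\label{Ric}
r_i=\frac{6}{a_i^2}+\frac{a_i^4-a_j^4-a_k^4}{a^2b^2c^2}-\frac{2n_i^2f^2}{a_i^4},\qquad r_4=\sum_{i=1}^3\frac{2n_i^2f^2}{a_i^4}.
\end{equation}
This is the formula of \cite[Section 4]{Rei}, whose $f$ is $2(k^2+kl+l^2)$ times ours if $d=1$. Only the squares $n_i^2$ enter, and we may permute the indices $1,2,3$. We will often use the variables
\[
\beta=\frac1{bc},\quad s=\log\frac cb,\quad Y=\frac{n_1f}{a^2},\quad w_i=2n_i^2f^2\beta,\quad W_\pm=w_2e^{2s}\pm w_3e^{-2s}.
\]
In these variables,
\begin{equation}\label{Ric2}
\begin{aligned}
r_1&=(6-2\cosh2s)/a^2+a^2\beta^2-2Y^2,\\
r_2+r_3&=\beta\,(12\cosh s-2a^2\beta-W_+),\\
r_3-r_2&=4\sinh(2s)/a^2+\beta\,(W_--12\sinh s),\\
r_4&=2Y^2+\beta W_+ .
\end{aligned}
\end{equation}
Thus \eqref{E} becomes a system for $(a,s,\beta,Y,w_2,w_3,X_1,\dots,X_4)$ which does not contain $n$. It also makes sense if $\beta$, $Y$ or the $w_i$ vanish. By \emph{convergence of solutions} we mean convergence of $\lambda$ and locally uniform convergence of these variables on the open interval where the limit exists.

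The metric extends smoothly to a singular orbit at $t=0$ in the following cases (see \cite[Sections 5--7]{Rei}).
\begin{enumerate}
\item[(S1)] The manifold is $L_n$. The functions $a,b,c$ are even and positive, and $f$ is odd with $f'(0)=1$.
\item[(S2)] The manifold is $SU(3)\times_{SU(2)}\mathbb{R}^3$, with $n=(0,1,-1)$. The function $a$ is odd with $a'(0)=2$, $f$ is even and positive, and $b(t)=c(-t)>0$.
\item[(S3)] The manifold is $E_m=SU(3)\times_{U(2)}(\mathbb{C}^2\otimes\det^m)$, with $n=(1,-m-1,m)$. The functions $a,f$ are odd with $a'(0)=f'(0)=1$, and $b,c$ are even with $b(0)=c(0)>0$.
\end{enumerate}
The doubles of the disc bundles are $\mathbb{P}(L_n\oplus\mathbb{C})$, an $S^3$-bundle over $S^5$, and the $S^4$-bundle $S(E_m\oplus\mathbb{R})$ over $\CP^2$. All are simply connected.

\begin{Le}\label{LeTopo}
The number $\Delta=n_1^2+n_1n_2+n_2^2$ is a homotopy invariant of $\mathbb{P}(L_n\oplus\mathbb{C})$. The manifolds $S(E_m\oplus\mathbb{R})$, $m\geq0$, are pairwise non-homeomorphic.
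\end{Le}

\begin{proof}
The integral cohomology of $\mathbb{P}(L_n\oplus\mathbb{C})$ has generators $x_1,x_2,x_3$ of degree two. The relations of degree four are the integral combinations
\[
\mu_1(x_1^2-x_1x_2+x_2^2)+\mu_2\,x_3(x_3+n_1x_1+n_2x_2).
\]
The Hessian determinant of this quadratic form is $2\mu_1\mu_2(3\mu_1-\Delta\mu_2)$. The discriminant of this binary cubic is $144\Delta^2$, and it is an invariant of the ring.

The Chern class of $E_m$ is $1+(2m+1)x+(m^2+m+1)x^2$, where $x$ generates $H^2$. So the first Pontryagin class of $S(E_m\oplus\mathbb{R})$ is $2(m^2+m+1)x^2$. Rational Pontryagin classes are topological invariants.
\end{proof}

\section{$S^5$ as singular orbit}\label{SecS5}

\subsection{The local solutions}

We need the local solutions together with their degenerate limits, so we construct them directly. For arbitrary $n$ let
\begin{gather*}
\zeta=\big(a'-2,\ aX_4,\ a(X_2+X_3),\ aY,\ s'-2s/a\big),\\
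\eta=(\beta,w_2,w_3,\tilde\kappa),\qquad \tilde\kappa=(s'+4s/a)/3 .
\end{gather*}
Then $aH=4+2\zeta_1+\zeta_2+2\zeta_3$, $s'=\tilde\kappa+\frac23\zeta_5$ and $s/a=\frac12\tilde\kappa-\frac16\zeta_5$. With $\cD=a\frac{d}{da}$, the equations \eqref{E} and \eqref{Ric2} become
\begin{equation}\label{Fuchs}
\begin{aligned}
\cD\zeta_1&=-2\zeta_1-\zeta_2-2\zeta_3+O(|\zeta|^2+|a|),\\
\cD\zeta_i&=-\zeta_i+O(|\zeta|^2+|a|)\qquad(i=2,3,4),\\
\cD\zeta_5&=-3\zeta_5-\tfrac12\tilde\kappa(\zeta_1+\zeta_2+2\zeta_3)+O(|\zeta|^2+|a|),\\
\cD\eta&=O(|\zeta|+|a|).
\end{aligned}
\end{equation}
The right-hand sides are analytic in $(a,\zeta,\eta,\lambda)$ near $a=0$, $\zeta=0$. On the invariant set $\{\zeta_4=0,\ w_2=w_3\}$ they are even in $a$.

By Theorem \ref{ThIVP}, there is a solution $g(\beta_0,w_0,\kappa,\lambda)$ in this set with $\zeta(0)=0$ and $\eta(0)=(\beta_0,w_0,w_0,\kappa)$. It depends continuously on its parameters, which we take nonnegative. If $\beta_0,w_0>0$, it is a metric satisfying (S2). By continuity, \eqref{R} holds for all parameters, and so does Lemma \ref{LeExist}. Multiplying the metric by $\ell^2$ changes $(\beta_0,\kappa,\lambda)$ into $(\beta_0/\ell^2,\kappa/\ell,\lambda/\ell^2)$.

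\begin{Le}\label{LeNeck}
Let $g_j$ be solutions of \eqref{E}, with degrees depending on $j$, whose Einstein constants tend to $\lambda$. Assume that for every large $L$ there are times $t_j\to0$ at which $(a,\zeta,\eta)$ converges to a point $(0,\zeta^L,\eta^L)$. Assume also that $\zeta^L\to0$ and $\eta^L\to\eta_0=(\beta_0,w_0,w_0,\kappa)$ for $L\to\infty$. Then $g_j$ converges to $g(\beta_0,w_0,\kappa,\lambda)$.
\end{Le}

\begin{proof}
The linear part of the $\zeta$-equations is triangular with diagonal entries at most $-1$. For a suitable Euclidean norm we therefore have
\[
\cD|\zeta|\leq-\tfrac12|\zeta|+Ca,\qquad|\cD\eta|\leq C(|\zeta|+a)
\]
in a neighborhood of $(0,0,\eta_0)$. Here and below, $C$ denotes varying constants. With $a^j=a(t_j)$, integration gives
\[
|\zeta|\leq|\zeta(t_j)|(a^j/a)^{1/2}+Ca,\qquad|\eta-\eta(t_j)|\leq C(|\zeta(t_j)|+a).
\]
For large $L$ and $j$, the solutions thus stay in the neighborhood until $a$ reaches a fixed value $a_*>0$. Every subsequential limit on $(0,a_*]$ satisfies $|\zeta|+|\eta-\eta_0|\leq Ca$, since $L$ is arbitrary.

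There is only one such solution. Indeed, the difference $(\delta\zeta,\delta\eta)$ of two of them satisfies
\[
\cD|\delta\zeta|\leq-\tfrac12|\delta\zeta|+Ca|\delta\eta|,\qquad|\cD\delta\eta|\leq C(|\delta\zeta|+a|\delta\eta|).
\]
For $N(a)=\sup_{(0,a]}|\delta\eta|$ this gives $|\delta\zeta|\leq CaN$ and $N\leq CaN$. Hence $N=0$ for small $a$. The time $t=t_j+\int da/a'$ converges too, and beyond $a_*$ we use continuous dependence on initial values.
\end{proof}

\subsection{The exit time}

We now consider $g(1,w_0,\kappa,\lambda)$ and write $w=w_2=w_3$. Let
\begin{gather*}
x=a^2/c^2,\qquad y=b^2/c^2,\qquad z=w\sqrt y,\\
p_1=X_1-X_3,\qquad p_2=X_3-X_2,\qquad p_3=X_2+X_3-2X_4 .
\end{gather*}
Then $x'=2p_1x$, $y'=-2p_2y$, $w'=-p_3w$ and $z'=-(p_2+p_3)z$. Moreover $p_j'+Hp_j=F_j/c^2$, where
\begin{align*}
F_1&=\frac{2(1-x)(3y-1-x)}{xy}+z,\\
F_2&=6-\frac6y+\frac{2(1-y^2)}{xy}+\frac{z(1-y^2)}{y^2},\\
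F_3&=6+\frac{6-2x}{y}-\frac{3z(1+y^2)}{y^2}.
\end{align*}
For $t\to0$ we have $H,p_1\to\infty$, $x\to0$, $p_2\to\kappa$ and $F_3\to12-6w_0$. Let $\kappa,\lambda>0$ and $0<w_0<2$. Then the five functions
\begin{equation}\label{Five}
H,\qquad1-x,\qquad p_1,\qquad p_2,\qquad p_3
\end{equation}
are positive for small $t>0$, locally uniformly in the parameters. The \emph{exit time} $T$ is the first time at which one of them vanishes. It exists by Lemma \ref{LeExist}. We define
\[
P_0=(1-x(T))H(T),\qquad P_j=p_j(T)\quad(j=1,2,3).
\]

\begin{Le}\label{LeExit}
Each of the functions \eqref{Five} which vanishes at $T$ has a negative derivative there. If $P_1=0$, then $x(T)<1$ and $y(T)<\frac23$. If $P_3=0$, then $w(T)>\sqrt{y(T)}$.
\end{Le}

\begin{proof}
On $(0,T]$ we have $x\leq1$ and $y<1$. The chain rule gives $F_j'=\sum_iA_{ji}p_i$ with
\begin{gather*}
A_{12}=-\frac{4(1-x^2)}{xy}-z,\qquad A_{13}=-z,\qquad A_{21}=-\frac{4(1-y^2)}{xy},\\
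A_{23}=-\frac{z(1-y^2)}{y^2},\qquad A_{31}=-\frac{4x}y,\qquad A_{32}=\frac{12-4x}{y}-\frac{3z(3-y^2)}{y^2}.
\end{gather*}
The first five are negative. Where $F_3=0$, we have
\[
y(1+y^2)A_{32}=-6(1-y)(1+4y+y^2)+2x(1-3y^2).
\]
This is negative for $x=0$ and equals $-4-6y(1-y)(3+y)$ for $x=1$. Hence $A_{32}<0$ there as well.

Let $p_j(T)=0$. Then $F_j(T)\leq0$. Suppose that $F_j(T)=0$. Shortly before $T$ we then have $F_j'\leq Cp_j$, so $-F_j(t)\leq C\int_t^Tp_j$. Integrating $(vp_j)'=vF_j/c^2$ gives $p_j(t)\leq C(T-t)\int_t^Tp_j$. This forces $p_j=0$ near $T$, which is absurd. Thus $F_j(T)<0$ and $p_j'(T)<0$.

The inequality $F_1<0$ requires $x<1$ and $3y<1+x$. The inequality $F_3<0$ requires $3z(1+y^2)>y(4+6y)$, hence $z>y$. If $x(T)=1$, it follows that $p_1(T)>0$, so $x'(T)>0$. Finally, $H'<0$ by \eqref{R}.
\end{proof}

In particular, $T$ and the $P_j$ are continuous in $(\kappa,\lambda,w_0)$. We will verify the hypotheses of Lemma \ref{LeTop}.

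\begin{Le}\label{LeLarge}
There is an $R>1$ such that the following holds for all $w_0\in(0,2)$. If $\max(\kappa,\lambda)\geq R$, then $P_1+P_2>0$. If $\kappa\geq R$ and $\lambda\leq1$, then $P_0P_2>0$.
\end{Le}

\begin{proof}
Take a sequence of parameters with $\kappa^2+\lambda\to\infty$ and rescale so that $\kappa^2+\lambda=1$. A subsequence converges to some $g(0,w_0,\hat\kappa,\hat\lambda)$. This solution has $\beta=0$ and $s''+Hs'=4\sinh(2s)/a^2$. So $s=0$ if $\hat\kappa=0$, and $p_2=s'>0$ throughout if $\hat\kappa>0$.

If $\hat\lambda>0$, then $H$ has a transversal zero $T_0$, and the rescaled exit times are at most $T_0+o(1)$. For $\hat\kappa>0$ we get $P_2>0$ eventually. For $\hat\kappa=0$ we get $y(T)\to1$, so $P_1>0$ by Lemma \ref{LeExit}.

If $\hat\lambda=0$, then $\hat\kappa=1$ and $X_4=X_2+X_3=0$. Hence $H=2X_1=2p_1+s'$ and
\[
(aa')'=6-2\cosh2s,\qquad(a^2s')'=4\sinh2s,\qquad(a^2p_1)'=6-2e^{2s}.
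\]
While $p_1\geq0$, we have $H>0$ and the solution persists. Suppose that this lasts forever. The first equation gives $a\leq2t$, and the second gives $s'\geq\delta/t$ for large $t$ and some $\delta>0$. Then $s\to\infty$, and the third equation makes $p_1$ negative. So $p_1$ has a first zero $T_1$. It changes sign there because $a^2p_1$ is strictly concave. The rescaled exit times are therefore at most $T_1+o(1)$. On $(0,T_1]$ the limit has $H,p_2>0$ and $x=a^2\beta e^{-s}=0$. Hence $P_0P_2>0$ eventually.
\end{proof}

\subsection{Small Einstein constants}

The next lemma is the main step.

\begin{Le}\label{LeSmall}
There is a $\lambda_-\in(0,1)$ such that $P_0+P_1+P_3>0$ for $\lambda=\lambda_-$ and all $\kappa\in(0,R]$, $w_0\in(0,2)$.
\end{Le}

\begin{proof}
Otherwise there is a sequence with $\lambda\to0$ and $P_0=P_1=P_3=0$. By Lemma \ref{LeExit}, its members have $H(T)=0$, $y(T)<\frac23$ and $w(T)>\sqrt{y(T)}$. The parameters are bounded. So there is a fixed $t_1>0$ with $y>\frac23$ and $\beta>\frac12$ on $(0,t_1]$, at which all variables are bounded and $x\geq x_0>0$. In particular $T>t_1$. All constants below are uniform along the sequence.

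\underline{Step 1: $(x,y,w)$ stays in a compact subset of $(0,\infty)^3$ on $[t_1,T]$.}
By monotonicity it suffices to bound $y(T)$ from below. Let $\ell=v^{1/7}$, $p_*=p_1+p_2+\frac13p_3$ and $F_*=F_1+F_2+\frac13F_3$. Then
\[
yF_*=2(y/x-1)(3-x-y)+2+2y-\tfrac23x-yz .
\]
At $y=0$ this is at most $-\frac83$. So there is a $y_1\in(0,\frac23)$ with $F_*\leq-1/y$ for $y\leq y_1$ and $F_*\leq C$ for $y\geq y_1$. Since $H\geq0$,
\[
(\ell^2p_*^2)'\leq2\,\frac{\ell^2}{c^2}\,F_*p_*,\qquad\text{where}\quad\frac{\ell^2}{c^2}=2^{-1/7}x^{2/7}y^{5/14}w^{1/7}.
\]
While $y\geq y_1$, the function $\ell^2p_*^2$ increases by at most $C\int w^{1/7}p_*\,dt$. This is bounded, because $x$ and $y$ are monotone and bounded away from $0$ and $\infty$, and $w^{1/7}p_3=-7(w^{1/7})'$. Afterwards it decreases by at least a fixed positive multiple of
\[
w(T)^{1/7}\int y^{-9/14}p_2\,dt\ \geq\ \tfrac79\,y(T)^{1/14}\big(y(T)^{-9/14}-y_1^{-9/14}\big).
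\]
Since $\ell^2p_*^2\geq0$, the value $y(T)$ cannot tend to $0$.

\underline{Step 2: A limit solution.}
Let $d\tau=dt/\ell$, with $\tau=0$ at $T$, and let a dot denote $d/d\tau$. Put
\[
\alpha=a^2\beta,\qquad\xi=(\log\alpha,\ \sqrt5\,s,\ -\log w),\qquad h=\ell H/7,\qquad\Lambda=\lambda\ell^2 .
\]
The components of $\dot\xi=\ell\,(2p_1+p_2,\sqrt5\,p_2,p_3)$ are positive for $\tau<0$. The Einstein equations become
\begin{equation}\label{Auto}
\begin{gathered}
\ddot\xi+6h\dot\xi=G(\xi),\qquad\dot h=-\tfrac17(\|\dot\xi\|^2+\Lambda),\qquad\dot\Lambda=2h\Lambda,\\
42h^2+6\Lambda=S(\xi)+\|\dot\xi\|^2 .
\end{gathered}
\end{equation}
Here $\|\dot\xi\|^2=\ell^2(|X|^2-H^2/7)$ is a fixed positive definite form. The functions $S=\ell^2\Scal$ and $G=\ell^2\beta\,(G_1,\sqrt5\,G_2,G_3)$ depend only on $\xi$, and
\begin{align*}
G_1&=(12-4\cosh2s)/\alpha+4\alpha-12\cosh s+2w\cosh2s,\\
G_2&=4\sinh s\,\big((2/\alpha+w)\cosh s-3\big),\\
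G_3&=12\cosh s-2\alpha-6w\cosh2s .
\end{align*}
The derivative of $42h^2+6\Lambda$ is $-12h\|\dot\xi\|^2\leq0$. With Step 1, it follows that $\xi,\dot\xi,h,\Lambda$ are bounded on $[t_1,T]$.

We have $H=7X_4+2p_1+p_2+3p_3$, so $X_4(T)\leq0$. Since $(vX_4)'=v(r_4-\lambda)$ and $vX_4$ vanishes at $t=0$, we have $2\beta w\leq r_4\leq\lambda$ at some time in $(0,T]$. At that time $\beta\to0$ along the sequence, so $\ell\to\infty$. As $\dot\ell=h\ell$, the $\tau$-length of $[t_1,T]$ tends to infinity. A subsequence therefore converges to a bounded solution of \eqref{Auto} on $(-\infty,0]$ with $h\geq0$, $h(0)=0$ and $\dot\xi\geq0$ componentwise.

For $\tau\to-\infty$, this solution has $\xi\to\xi_*$ by monotonicity. Since all derivatives are bounded, $\dot\xi,\ddot\xi\to0$ and $G(\xi_*)=0$. The monotone functions $h$ and $\Lambda$ converge as well. Hence $\dot h\to0$, $\Lambda\to0$ and $h\to h_*:=(S(\xi_*)/42)^{1/2}$.

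\underline{Step 3: The linearization at $\xi_*$.}
For $s=0$ we have $3G_1+G_3=24/\alpha+10\alpha-24>0$. So $s>0$ at $\xi_*$, and $w=3/\cosh s-2/\alpha$. With $\alpha=k\cosh s$, the equations $3G_1+G_3=0$ and $G_3=0$ read
\[
(12+12k-5k^2)\cosh^2s=24,\qquad(k^2+12k-12)\cosh^2s=9k-6 .
\]
They imply $(5k-6)(3k^2-4k+12)=0$. Thus
\[
\cosh s=\frac{\sqrt5}2,\qquad\alpha=\frac3{\sqrt5},\qquad w=\frac8{3\sqrt5}.
\]
All $r_i$ equal $8\beta/\sqrt5$ at this point, so $h_*^2=4\ell^2\beta/(3\sqrt5)$. Differentiation gives
\[
dG(\xi_*)=h_*^2\begin{pmatrix}3/2&-11/2&-6\\-25/2&9/2&-10\\-9/2&-15/2&18\end{pmatrix}.
\]
For $\varpi=(15,10,7)$ we get $\varpi\,dG(\xi_*)=-h_*^2(134,90,64)$. This is smaller than $-\frac{17}2h_*^2\varpi$ in each component. Let $U=\varpi\cdot\dot\xi$ and differentiate the first equation of \eqref{Auto}. Wherever $\xi$ is close to $\xi_*$ and $\dot\xi\geq0$, we obtain
\begin{equation}\label{Sturm}
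\ddot U+6h\dot U+\big(6\dot h+\tfrac{17}2h_*^2\big)U\leq0 .
\end{equation}

\underline{Step 4: The contradiction.}
For the limit solution, \eqref{Sturm} shows that $\dot U\exp(6\int_0^\tau h)$ is nonincreasing near $-\infty$. It tends to $0$ there, so $\dot U\leq0$. Since $U\geq0$ also tends to $0$, it vanishes near $-\infty$. By uniqueness $\xi\equiv\xi_*$, and \eqref{Auto} gives $\dot h=h^2-h_*^2$. We rescale $\tau$ so that $h_*=1$. Then $h=-\tanh\tau$.

On any fixed interval $(-L,0)$, the late members of our sequence therefore satisfy \eqref{Sturm}. For them $W=U\exp(3\int_0^\tau h)$ is positive, and
\[
\ddot W+qW\leq0,\qquad q=\tfrac{17}2+3\dot h-9h^2\ \longrightarrow\ 6\sech^2\tau-\tfrac12
\]
uniformly. For every smooth $\phi$ with compact support in $(-L,0)$, this implies
\[
\int(\dot\phi^2-q\phi^2)\geq\int W^2\Big(\frac{d}{d\tau}\frac\phi W\Big)^2\geq0 .
\]
Passing to the limit, $\int(\dot\phi^2-(6\sech^2\tau-\frac12)\phi^2)\geq0$ for all $\phi\in H^1_0(-\infty,0)$. But $\phi=\tanh\tau\sech\tau$ lies in this space and solves $\ddot\phi+(6\sech^2\tau-1)\phi=0$. For it the integral is $-\frac12\int\phi^2<0$.
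\end{proof}

\subsection{Totally geodesic orbits}

It remains to choose $\kappa_-$ and $w_\pm$. For $(\kappa,\lambda,w_0)$ in the compact set $[0,R]\times[\lambda_-,R]\times[0,2]$, the solutions exist and depend continuously on the parameters up to the zero of $H$. We apply Lemma \ref{LeExit} three times.

If $\kappa=0$, then $y\equiv1$. So $y(T)>\frac23$ and $P_1>0$ for a small $\kappa=\kappa_->0$. Next, $y(T)$ has a positive lower bound and $w(T)\leq w_0$. So $P_3>0$ for a small $w_0=w_->0$. Finally, if $w_0=2$, then $w=2+O(t^4)$ and
\[
p_3'+Hp_3=\beta G_3=-(8+18\kappa^2)t^2+O(t^4),
\]
so $p_3<0$ for small $t>0$. Hence $T\to0$ uniformly for $w_0\to2$, and $P_1>0$ for some $w_0=w_+\in(w_-,2)$.

With Lemmas \ref{LeLarge} and \ref{LeSmall}, all hypotheses of Lemma \ref{LeTop} hold on
\[
\mathcal{P}=[\kappa_-,R]\times[\lambda_-,R]\times[w_-,w_+].
\]
For $\pi=(\kappa,\lambda,w_0)\in\mathcal{P}$ we write $g(\pi)=g(1,w_0,\kappa,\lambda)$.

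\begin{Le}\label{LeStable}
For each large $m$, let $g_m(\pi)$ be a family of solutions of \eqref{E} which is continuous in $\pi\in\mathcal{P}$. Assume that $g_m(\pi_m)\to g(\pi)$ whenever $m\to\infty$ and $\pi_m\to\pi$. Then for every sufficiently large $m$, one of the $g_m(\pi)$ has a totally geodesic principal orbit.
\end{Le}

\begin{proof}
Fix $t_0>0$ below all exit times of the $g(\pi)$. Let $T_m(\pi)$ be the first time after $t_0$ at which one of the functions \eqref{Five} vanishes for $g_m(\pi)$. By Lemma \ref{LeExit} and compactness, for large $m$ this time exists, all zeros at it are transversal, and $x$ is smaller than $1$ if $p_1$ vanishes. Hence $T_m$ and the corresponding functions $P_j^m$ are continuous, and they converge uniformly to $T$ and $P_j$.

The conditions (1)--(5) of Lemma \ref{LeTop} are strict inequalities on compact sets, so they hold for the $P^m_j$. At a common zero we have $p_1=p_2=p_3=0$ and $x<1$, hence $H=0$. So all $X_i$ vanish.
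\end{proof}

Applying the lemma to $g_m(\pi)=g(\pi)$ and reflecting, we have proven our first theorem.

\begin{Th}\label{ThS5}
The double of $SU(3)\times_{SU(2)}D^3$, which is an $S^3$-bundle over $S^5$, carries an invariant Einstein metric with positive scalar curvature and principal orbit $N^{1,-1}$.
\end{Th}

\section{$SU(3)/U(1)^2$ as singular orbit}\label{SecF}

\subsection{Small fibers}\label{SecSmall}

Let $\nu=|n_1|\leq1$. We substitute $t=\varepsilon\tau$, $a=\varepsilon\hat a$, $f=\varepsilon\hat f$, $s=\varepsilon\hat s$ and $\omega_i=\varepsilon n_i$, so that $w_i=2\omega_i^2\hat f^2\beta$. Let $\Box u=\ddot u+\varepsilon H\dot u$, where the dot is $d/d\tau$ and $\varepsilon H$ is the logarithmic $\tau$-derivative of $\hat a^2\hat f\beta^{-2}$. Then \eqref{E} becomes
\begin{equation}\label{Inner}
\begin{aligned}
\Box\log\hat a&=(6-2\cosh2\varepsilon\hat s)/\hat a^2-2\nu^2\hat f^2/\hat a^4+\varepsilon^2(\varepsilon^2\hat a^2\beta^2-\lambda),\\
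\Box\log\hat f&=2\nu^2\hat f^2/\hat a^4+\varepsilon^2(\beta W_+-\lambda),\\
\Box\log\beta&=\varepsilon^2\big(2\lambda-\beta(12\cosh\varepsilon\hat s-2\varepsilon^2\hat a^2\beta-W_+)\big),\\
\Box\hat s&=4\sinh(2\varepsilon\hat s)/(\varepsilon\hat a^2)+\varepsilon\beta(W_--12\sinh\varepsilon\hat s).
\end{aligned}
\end{equation}
This system is analytic in $(\varepsilon,\omega_2,\omega_3,\lambda)$, also at $\varepsilon=0$. For $\varepsilon=0$ and $\beta=1$, the first two equations are those of a Ricci-flat four-manifold and the last one is linear. With $V=(r^2-2\mu r+\nu^2)/(r^2-\nu^2)$ and $d\tau=dr/\sqrt V$, we have the solutions
\begin{equation}\label{Model}
\hat a^2=4(r^2-\nu^2),\qquad\hat f^2=K^2V,\qquad\beta=1,\qquad\hat s=\kappa(r-\mu)
\end{equation}
on $r\geq r_0$, where $\tau=0$ at $r_0$. The constants are as follows (see Page \cite{Page}).
\begin{center}
\begin{tabular}{|l|c|c|c|c|}\hline
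&$\nu$&$\mu$&$K$&$r_0$\\\hline
Schwarzschild&$0$&$1/2$&$2$&$1$\\
Taub-bolt&$1$&$5/4$&$4$&$2$\\
Taub-NUT&$1$&$1$&$4$&$1$\\\hline
\end{tabular}
\end{center}
The equation for $\hat s$ is $\frac{d}{dr}\big((r^2-2\mu r+\nu^2)\frac{d\hat s}{dr}\big)=2\hat s$, which $r-\mu$ clearly solves.

\begin{Le}\label{LeGlue}
Consider solutions of \eqref{Inner} which depend continuously on $(\varepsilon,\omega_2,\omega_3,\kappa,\lambda)$ and agree with one of the solutions \eqref{Model} for $\varepsilon=0$. If $\varepsilon\to0$ from above and $(2K^2\omega_2^2,2K^2\omega_3^2,\kappa,\lambda)\to(w_0,w_0,\kappa_0,\lambda_0)$, the corresponding solutions of \eqref{E} converge to $g(1,w_0,\kappa_0,\lambda_0)$.
\end{Le}

\begin{proof}
The variables $\zeta$ and $\eta$ are given by
\[
\zeta=\Big(\dot{\hat a}-2,\ \frac{\hat a\dot{\hat f}}{\hat f},\ -\frac{\hat a\dot\beta}{\beta},\ \frac{n_1\hat f}{\hat a},\ \dot{\hat s}-\frac{2\hat s}{\hat a}\Big),\qquad\tilde\kappa=\frac13\Big(\dot{\hat s}+\frac{4\hat s}{\hat a}\Big).
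\]
At the time $t=\varepsilon L$ they converge to their values for \eqref{Model} at $\tau=L$. For $L\to\infty$ these values tend to $0$ and $(1,w_0,w_0,\kappa_0)$. Now apply Lemma \ref{LeNeck}.
\end{proof}

In this section we use the first two lines of the table. There $\hat a(0)>0$, $\hat f(0)=0$ and $\dot{\hat f}(0)=1$. For $U=(\log\hat a,\log(\hat f/\tau),-\log\beta,\hat s)$, the system \eqref{Inner} has the form
\[
\tau\ddot U_i=-\dot U_i+\tau(\dots)\quad(i\neq2),\qquad\tau\ddot U_2=-2(\dot U_1+\dot U_2+\dot U_3)+\tau(\dots),
\]
where the omitted terms are analytic in $(\tau^2,U,\dot U)$ and the parameters. Theorem \ref{ThIVP} applies to $(U,\dot U)$. We take $\dot U(0)=0$ and the value of $U(0)$ from \eqref{Model}. By uniqueness $U$ is even. For $\varepsilon>0$ we obtain Einstein metrics which satisfy (S1), and Lemma \ref{LeGlue} applies to them.

\underline{Closed manifolds.} Let $m=|n_2|\to\infty$, so that $n_3^2/n_2^2\to1$. For $\pi\in\mathcal{P}$, let $g_m(\pi)$ be the above metric with $\varepsilon=\sqrt{w_0/2}\,/(Km)$. By Lemmas \ref{LeGlue} and \ref{LeStable}, for large $m$ one of these metrics has a totally geodesic orbit. Reflection yields an Einstein metric on $\mathbb{P}(L_n\oplus\mathbb{C})$.

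\underline{Ricci-flat metrics.} Now fix any $n$ with $|n_1|\leq1$, put $\kappa=\lambda=0$, and let $\varepsilon\to0$. The metrics converge to $g(1,0,0,0)$. This solution is given by
\[
b=c,\qquad X_4=0,\qquad a'=2-a^2/b^2,\qquad b'=a/b ,
\]
and is the $G_2$-metric of Bryant and Salamon \cite{BS}. It exists for all $t$, and $a/b$, $a'$, $b'$ tend to $1$.

In the time $\int dt/c$, equation \eqref{E} with $\lambda=0$ is an autonomous system for $\log(a/c)$, $\log(b/c)$, the $cX_i$ and $\Omega=(\sum n_i^2)f^2/c^2$. The solution above converges to the equilibrium $a=b=c$, $(cX_i)=(1,1,1,0)$, $\Omega=0$. The linearization there is block triangular. The variables $\Omega$ and $cX_4$ contribute the eigenvalues $-2$ and $-5$. Each of $\log(a/c)$ and $\log(b/c)$ contributes the roots $-1,-4$ of $\sigma^2+5\sigma+4$. The remaining variable $cX_3$ contributes $-10$.

So the equilibrium is a sink, and for small $\varepsilon$ our metrics converge to it exponentially. They are complete, $a/t$, $b/t$, $c/t$ tend to $1$, and $f$ has a positive limit.

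\subsection{The obstruction}

Let $g$ be an invariant Einstein metric with singular orbit $\F$ at $t=0$. In this subsection a prime denotes the derivative with respect to $\rho=\int_0^tf\,dt$. For $i=1,2,3$ we put
\[
\varphi=f^2,\quad u_i=2X_i/f,\quad q_i=2|n_i|/a_i^2,\quad e_i=q_i-u_i ,
\]
and we let $u$, $q$, $D$ be the sums of the $u_i$, $q_i$, $e_i$. Then $q_i'=-u_iq_i$. The equation \eqref{E} for $X_4$ and its difference with \eqref{R} give
\begin{equation}\label{Null}
\varphi''+u\varphi'=\varphi\sum q_i^2-2\lambda,\qquad u'=-\tfrac12\sum(u_i^2+q_i^2),\qquad D'=\tfrac12\sum e_i^2 .
\end{equation}
The second equation is a Riemannian form of the Raychaudhuri equation for null geodesics. At $\rho=0$ we have $\varphi=0$, $\varphi'=2$ and, by \eqref{E}, $u_i=r_i-\lambda$.

Assume that $2\leq|n_1|\leq|n_2|\leq|n_3|$. Then $|n_3|=|n_1|+|n_2|\geq4$. By \eqref{Ric}, at $\rho=0$ we have
\begin{equation}\label{Dzero}
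D-3\lambda\ \geq\ \frac4{a^2}+\frac4{b^2}+\frac8{c^2}-r_1-r_2-r_3\ =\ \frac{(c^2-a^2-b^2)^2}{a^2b^2c^2}\ \geq\ 0 .
\end{equation}
The first inequality is strict unless $(|n_1|,|n_2|,|n_3|)=(2,2,4)$.

If $g$ is complete and Ricci-flat on $L_n$, then $(vX_4)_t=vr_4>0$. So $f$ increases and $\rho$ ranges over $[0,\infty)$. Since $D'\geq D^2/6$, we must have $D(0)\leq0$. Only the case $(2,2,4)$ remains. For closed manifolds we need a finer estimate.

\begin{Le}\label{LeObs}
Let $\lambda>0$ and $D(0)\geq3\lambda$. If $u\geq0$ on $[0,\rho_*]$, then $\varphi'(\rho_*)>0$.
\end{Le}

\begin{proof}
We have $D>0$ and $q=u+D$. Let
\[
\Gamma=\varphi'-\tfrac13\varphi u,\qquad M=\max\big(u+D,\ \tfrac56u+\tfrac76D\big),\qquad J=D(\varphi'+\varphi M).
\]
Then $\Gamma(0)=2$ and $J(0)\geq6\lambda$. We claim that, as long as $\Gamma\geq0$,
\begin{equation}\label{Jineq}
J'\geq\tfrac13D\,(J-6\lambda)
\end{equation}
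except at the one possible point where $u=D$.

Write $M=\theta_1u+\theta_2D$ and $\gamma=\varphi'/\varphi\geq u/3$. By \eqref{Null}, the difference of the two sides of \eqref{Jineq}, divided by $\varphi$, is
\begin{multline*}
(\gamma+M)\Big(\tfrac12\sum e_i^2-\tfrac13D^2\Big)\\
+D\Big((M-u)\gamma+(1-\theta_1)\sum q_i^2+\theta_1\sum q_ie_i+\tfrac12(\theta_2-\theta_1)\sum e_i^2\Big).
\end{multline*}
By homogeneity we may take $D=1$. Let $q^\circ,e^\circ\in\mathbb{R}^3$ be the parts of $(q_i)$ and $(e_i)$ with sum zero. Since $q_i\geq0$, we have $|q^\circ|^2\leq\frac23q^2$. The expression equals $I_1+I_2$ with
\begin{align*}
I_1&=\gamma\big(M-u-\tfrac16\big)-\tfrac16M+\tfrac13(1-\theta_1)q^2+\tfrac13\theta_1q+\tfrac16(\theta_2-\theta_1),\\
I_2&=\tfrac12(\gamma+M+\theta_2-\theta_1)|e^\circ|^2+\theta_1\,q^\circ\cdot e^\circ+(1-\theta_1)|q^\circ|^2 .
\end{align*}
Both increase with $\gamma$, so we may take $\gamma=u/3$.

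If $u\geq1$, then $\theta_1=\theta_2=1$. We get $I_1=(8u+3)/18$ and $I_2\geq-(u+1)^2/(4u+3)$. The sum is positive because $14u^2>9$. If $u\leq1$, then $(\theta_1,\theta_2)=(\frac56,\frac76)$ and $I_1=\frac7{36}(3u+1)$. Moreover,
\[
I_2\geq\tfrac34|e^\circ|^2+\tfrac56\,q^\circ\cdot e^\circ+\tfrac16|q^\circ|^2\geq-\tfrac7{162}(u+1)^2\geq-\tfrac7{162}(3u+1).
\]
This proves \eqref{Jineq}. Hence $J\geq6\lambda$ as long as $\Gamma\geq0$.

On the other hand, \eqref{Null} gives
\begin{align*}
\Gamma'+\tfrac43u\Gamma&=\varphi\Big(\tfrac76\sum q_i^2+\tfrac16\sum u_i^2-\tfrac49u^2\Big)-2\lambda\\
&\geq\tfrac7{18}\varphi D(2u+D)-2\lambda .
\end{align*}
Since $\frac13u+M\leq\frac76(2u+D)$, we have $2\lambda\leq\frac13J\leq\frac13D\Gamma+\frac7{18}\varphi D(2u+D)$. Thus $\Gamma'\geq-\frac13(4u+D)\Gamma$. So $\Gamma$ stays positive on $[0,\rho_*]$, and so does $\varphi'$.
\end{proof}

Now let $g$ be an invariant Einstein metric on $\mathbb{P}(L_n\oplus\mathbb{C})$ with $\min|n_i|\geq2$. At the maximum of $\varphi$, \eqref{Null} shows $\lambda>0$. Since $u$ is decreasing, there is a $\rho_*$, possibly an endpoint, with $u\geq0$ before it and $u\leq0$ after it. By \eqref{Dzero} and Lemma \ref{LeObs}, $\varphi'(\rho_*)>0$; this is trivial if $\rho_*=0$. The same argument, started at the other singular orbit, gives $\varphi'(\rho_*)<0$. This is a contradiction. Together with Subsection \ref{SecSmall} and Lemma \ref{LeTopo}, we have proven the following.

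\begin{Th}\label{ThS2}
Let $L_n$ be a complex line bundle over $SU(3)/U(1)^2$.
\begin{enumerate}
\item If $\min|n_i|\geq2$, then $\mathbb{P}(L_n\oplus\mathbb{C})$ has no invariant Einstein metric.
\item There is an $m_0$ such that $\mathbb{P}(L_n\oplus\mathbb{C})$ has an invariant Einstein metric with positive scalar curvature whenever $\min|n_i|\leq1$ and $\max|n_i|\geq m_0$.
\end{enumerate}
Each of the two families $n=(0,m,-m)$ and $n=(1,m,-m-1)$ contains infinitely many homotopy types.
\end{Th}

The bundles with $(|n_1|,|n_2|,|n_3|)=(2,2,4)$ up to order are the canonical bundles of the invariant complex structures on $\F$. They carry the complete invariant Ricci-flat metrics of Calabi \cite{Cal}. The noncompact case is therefore settled without exceptions.

\begin{Th}\label{ThRF}
The total space of $L_n$ has a complete invariant Ricci-flat metric if and only if $\min|n_i|\leq1$ or $L_n$ is the canonical bundle of an invariant complex structure. In the first case there are such metrics with $a/t,b/t,c/t\to1$ and $f\to f_\infty\in(0,\infty)$.
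\end{Th}

\begin{Rem}
For $n=0$ and $n=(1,1,-2)$, Einstein metrics on $\mathbb{P}(L_n\oplus\mathbb{C})$ and Ricci-flat metrics on $L_n$ are known from \cite{BB} and \cite{PP}. For $S^2$-bundles over products of K\"ahler-Einstein manifolds, see Wang, Wang \cite{WW}. In those constructions the Euler class is bounded in terms of the first Chern class of the base. In our theorems it is unbounded.
\end{Rem}

\section{$\CP^2$ as singular orbit}\label{SecCP}

Let $n=(1,-m-1,m)$. We use the Taub-NUT line of the table and write
\[
\hat a=\tau e^{U_1},\qquad\hat f=\tau e^{U_2},\qquad\beta=e^{-U_3},\qquad\hat s=U_4,\qquad U=\tau^2Z .
\]
With $\cD=\tau\frac d{d\tau}$, the system \eqref{Inner} is equivalent to
\begin{align*}
(\cD+1)(\cD+4)(2U_1+U_2)+6\cD U_3&=-3\varepsilon^2\lambda\tau^2+O(\tau^4),\\
(\cD-2)(\cD+4)(U_1-U_2)&=O(\tau^4),\\
\cD(\cD+2)U_3&=\varepsilon^2(12-2\lambda)\tau^2+O(\tau^4),\\
(\cD-2)(\cD+4)U_4&=O(\tau^4).
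\end{align*}
Here $O(\tau^4)$ stands for $\tau^4$ times an analytic function of $\tau^2$, $Z$, $\cD Z$ and the parameters. After division by $\tau^2$, this is a system for $(Z,\cD Z)$ of the type in Theorem \ref{ThIVP}, with eigenvalues in $\{0,-2,-3,-4,-6\}$.

The values of $Z_1-Z_2$ and $Z_4$ at $\tau=0$ are free, and we take them from \eqref{Model}. The first and the third equation determine the other two initial values as continuous functions of $\varepsilon$ and $\lambda$. The solution $Z$ is even. It therefore satisfies (S3) for $\varepsilon>0$, and by uniqueness it agrees with \eqref{Model} for $\varepsilon=0$.

For $\pi\in\mathcal{P}$ we again choose $\varepsilon=\sqrt{w_0/2}\,/(K|n_2|)$. By Lemmas \ref{LeGlue} and \ref{LeStable}, for every large $m$ one of these Einstein metrics on a neighborhood of the zero section of $E_m$ has a totally geodesic orbit. Reflection and Lemma \ref{LeTopo} give our last theorem.

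\begin{Th}\label{ThS4}
For every sufficiently large $m$, the $S^4$-bundle $S(E_m\oplus\mathbb{R})$ over $\CP^2$ carries an invariant Einstein metric with positive scalar curvature. Its principal orbit is the generic Aloff-Wallach space $N^{-m,m+1}\cong N^{m,1}$. These manifolds are simply connected and pairwise non-homeomorphic.
\end{Th}

\begin{Rem}
The maximum principle of Lemma \ref{LeExit} uses $n_1=0$, and its application requires a solution which starts at $S^5$. This is why the closed examples in Theorems \ref{ThS2} and \ref{ThS4} are obtained only for large degrees. The remaining small degrees, and closed manifolds whose two singular orbits are of different types, are not treated here.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{Baz} Ya. V. Bazaikin, On the new examples of complete noncompact Spin(7)-holonomy metrics, Siberian Math. J. 48 (2007).
\bibitem{BB} L. B\'erard-Bergery, Sur de nouvelles vari\'et\'es riemanniennes d'Einstein, Publ. Inst. \'Elie Cartan 6 (1982).
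\bibitem{Boe} C. B\"ohm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, Invent. Math. 134 (1998).
\bibitem{BS} R. Bryant, S. Salamon, On the construction of some complete metrics with exceptional holonomy, Duke Math. J. 58 (1989).
\bibitem{Cal} E. Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{Chi1} H. Chi, Spin(7) metrics of cohomogeneity one with Aloff--Wallach spaces as principal orbits, arXiv:2101.09676.
\bibitem{Chi2} H. Chi, Cohomogeneity one Spin(7) metrics with generic Aloff--Wallach spaces as principal orbits, arXiv:2512.21267.
\bibitem{Chi3} H. Chi, Positive Einstein metrics with $\mathbb{S}^{4m+3}$ as principal orbit, arXiv:2210.13216.
\bibitem{Chi4} H. Chi, Examples of cohomogeneity one Einstein metrics via a structural criterion, arXiv:2612.09848.
\bibitem{EW} J.-H. Eschenburg, M. Y. Wang, The initial value problem for cohomogeneity one Einstein metrics, J. Geom. Anal. 10 (2000).
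\bibitem{Fos} L. Foscolo, ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface, J. Differential Geom. 112 (2019).
\bibitem{FH} L. Foscolo, M. Haskins, New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$, Ann. of Math. 185 (2017).
\bibitem{KS} N. Koiso, Y. Sakane, Non-homogeneous K\"ahler-Einstein metrics on compact complex manifolds, Lecture Notes in Math. 1201 (1986).
\bibitem{Leh} F. Lehmann, Geometric transitions with Spin(7) holonomy via a dynamical system, arXiv:2012.11758.
\bibitem{Page} D. N. Page, Taub-NUT instanton with an horizon, Phys. Lett. B 78 (1978).
\bibitem{PP} D. N. Page, C. N. Pope, Inhomogeneous Einstein metrics on complex line bundles, Class. Quantum Grav. 4 (1987).
\bibitem{Rei} F. Reidegeld, Exceptional holonomy and Einstein metrics constructed from Aloff-Wallach spaces, arXiv:1004.4788.
\bibitem{Sif} A. Siffert, Quantized Einstein metrics on $S^7$ with $SU(3)$-symmetry, arXiv:2609.02788.
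\bibitem{WW} J. Wang, M. Y. Wang, Einstein metrics on $S^2$-bundles, Math. Ann. 310 (1998).
\bibitem{Waz} T. Wa\.zewski, Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires, Ann. Soc. Polon. Math. 20 (1947).
\end{thebibliography}

\end{document}
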